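\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=24mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainone}{Main Result 1}
\newtheorem*{maintwo}{Main Result 2}
\newtheorem*{mainthree}{Main Result 3}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathbb{G}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Similarity radii and deformation rigidity]{Similarity radii and deformation rigidity for non-amenable groups}
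\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-amenable discrete group has, for each $c>1$, a uniformly bounded representation of norm $c$ that is not similar to any representation of smaller norm. The same holds for non-amenable locally compact groups that are inner amenable. The construction adapts the interpolation method of Khosravi and Youn, and it shows that Pisier's hierarchy of operator-valued multipliers is strict for every non-amenable discrete group. Next, we prove that a discrete group is deformation rigid in the sense of Burger, Ozawa and Thom if and only if it is amenable. Finally, we use interpolation to show that the Day--Dixmier theorem fails for amenable discrete quantum groups, for instance for the dual of $SU_q(2)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a locally compact group. Representations of $G$ act on Hilbert spaces and are strongly continuous. A representation $\pi$ is \textit{uniformly bounded} if $\norm{\pi}=\sup_{g\in G}\norm{\pi(g)}$ is finite, and \textit{unitarizable} if $T\pi(\cdot)T^{-1}$ is unitary for some invertible operator $T$. We define the \textit{similarity radius} of $\pi$ by
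\begin{equation}
\rad(\pi)=\inf\left\{\norm{T\pi(\cdot)T^{-1}}: T\in B(H_\pi)\text{ invertible}\right\}.
\end{equation}

Day \cite{Da50} and Dixmier \cite{Di50} showed that amenability makes all uniformly bounded representations unitarizable, and Dixmier asked about the converse. For discrete groups, the converse was recently proved by OpenAI \cite{OA26a}. The non-unitarizable representations in \cite{OA26a} are $2\times2$ upper triangular with unitary diagonal. Conjugation by $\operatorname{diag}(t,1)$ with $t\to0$ therefore shows that they have radius $1$. This leaves open the possibility that, on some non-amenable group, every uniformly bounded representation can be made almost unitary. Our main concern is the following stronger form of Dixmier's problem.
\begin{enumerate}
\item[(1)] If the similarity radii of the uniformly bounded representations of $G$ have a common bound, must $G$ be amenable?
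\end{enumerate}

For the semigroup $\mathbb N$, the existence of such a bound was a problem of Peller \cite{Pe82}, answered negatively by Kalton and Le Merdy \cite{KL02}. For groups, it is tied to the decreasing hierarchy of multiplier spaces $\mathrm M_d(G)$ of Pisier \cite{Pi05}, and to their operator-valued versions $\mathrm M_d(G;H)$. Pisier proved that the hierarchy is strict for non-abelian free groups, and his results yield unbounded radii for these groups. We know of no earlier representation of radius larger than $1$ on a discrete group without non-abelian free subgroups.

Our first main result answers Question (1) for all discrete groups and determines the possible radii. It holds for all \textit{inner amenable} locally compact groups, in the sense recalled in Section \ref{sec-rep}. This class contains every group with a compact conjugation invariant neighbourhood of the identity, and in particular every discrete group.

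\begin{mainone}
Let $G$ be a non-amenable, inner amenable locally compact group, and let $c>1$. There is an analytic family $(\pi_z)_{|\re z|\leq1}$ of representations of $G$ such that
\begin{equation}
\rad(\pi_z)=\norm{\pi_z}=c^{|\re z|}.
\end{equation}
If $G$ is discrete, then moreover $\mathrm M_{d+1}(G;\ell^2)\neq \mathrm M_d(G;\ell^2)$ for every $d\geq1$.
\end{mainone}

Thus the set of radii of a discrete group is $\{1\}$ or $[1,\infty)$, according as the group is amenable or not. The family $(\pi_z)$ may be compared with that of Pytlik and Szwarc for free groups \cite{PS86}. We do not settle Dixmier's problem for arbitrary locally compact groups, nor the strictness of the scalar-valued hierarchy.

The proof follows the scheme of Khosravi and Youn \cite[Section 3.2]{KY26} for non-Kac compact quantum groups. They conjugate a representation by a fractional power of a positive matrix, control the norm by the three-lines theorem, and take a direct sum in which each exponent is tuned to its summand. Their matrices are the modular matrices $Q_\alpha$, for which a group offers no analogue. Our substitute is an operator
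\begin{equation}
Q=1+\sum_{j=1}^R L^j\,u^{j-1}pu^{1-j}
\end{equation}
on $L^2(G)\otimes\C^n$. Here $p$ is a projection, and $u$ is a unitary commuting with left translations that carries the range of \textit{every} translate of $p$ almost into the range of $p$. As a result, a single group element changes $Q$ by a factor of at most about $L$, whereas $R$ steps of $u$ change it by about $L^R$. The idea of combining a sparse orientation of a Cayley graph with a random matrix comes from \cite{OA26a}, although we use no theorem of that paper.

On the imaginary axis, the family $(\pi_z)$ is a deformation of unitary representations. Following Burger, Ozawa and Thom \cite{BOT13}, call a unitary representation $\pi$ of a discrete group $G$ \textit{locally rigid} if every unitary representation $\sigma$ on $H_\pi$ with $\sup_g\norm{\pi(g)-\sigma(g)}$ small enough is unitarily equivalent to $\pi$. The group is \textit{deformation rigid} if all its unitary representations are locally rigid. Amenable groups are deformation rigid, and it is shown in \cite{BOT13} that groups containing $\mathbb F_2$ are not. The remaining case was left open.
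\begin{enumerate}
\item[(2)] Is every deformation rigid discrete group amenable?
\end{enumerate}
The parallel question for strong Ulam stability, which concerns approximate representations, was settled for countable groups in \cite{OA26b}. Our second main result answers Question (2). Its proof uses the same sparse orientations, now at infinitely many scales, and needs no interpolation.

\begin{maintwo}
Let $G$ be a non-amenable discrete group with left regular representation $\lambda$, and let $\varepsilon>0$. For some finite $k$, the representation $\lambda^{\oplus\infty}$ is within uniform distance $\varepsilon$ of a unitary representation equivalent to $\lambda^{\oplus k}$. Consequently, a discrete group is deformation rigid if and only if it is amenable.
\end{maintwo}

Lastly, we return to quantum groups. Brannan and Youn \cite[Question 2]{BY19} asked whether the Day--Dixmier theorem extends to amenable quantum groups. They gave compact counterexamples, proved the theorem for amenable discrete quantum groups of Kac type, and conjectured that the Kac condition is necessary. The discrete examples in \cite{KY26} are all non-amenable, so the following case remained.
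\begin{enumerate}
\item[(3)] Is every non-degenerate representation of an amenable discrete quantum group unitarizable?
\end{enumerate}
For a discrete quantum group $\g$ and $s\in\Irr(\widehat\g)$, let $d_s$ be the quantum dimension of $s$. Let $m_s$ be the largest number of irreducible summands, counted with multiplicity, of $\alpha\otimes s$ or $\alpha\otimes\overline s$ for $\alpha\in\Irr(\widehat\g)$.

\begin{mainthree}
Let $\g$ be a discrete quantum group such that
\begin{equation}\label{eq-criterion}
\sup_{s\in\Irr(\widehat\g)}\frac{\log d_s}{\log(1+m_s)}=\infty.
\end{equation}
Then $\g$ has non-unitarizable non-degenerate representations with norms arbitrarily close to $1$. This covers all non-Kac $\g$ of subexponential growth, so Question (3) has a negative answer.
\end{mainthree}

\section{Preliminaries}

\subsection{Representations and interpolation}\label{sec-rep}

Let $G$ be a locally compact group with left Haar measure and modular function $\Delta_G$. The left and right regular representations on $L^2(G)$ are
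\[
(\lambda(g)\xi)(x)=\xi(g^{-1}x),\qquad (\rho(g)\xi)(x)=\Delta_G(g)^{1/2}\xi(xg).
\]
We call $G$ \textit{inner amenable} if there is a net of unit vectors $\xi_i\in L^2(G)$ such that $\norm{\lambda(g)\rho(g)\xi_i-\xi_i}\to0$ for each $g\in G$; see \cite{LP91}. For discrete $G$ one can take $\xi_i=\delta_e$.

For an operator $X$ between two spaces of the form $L^2(G)\otimes H$, we write
\[
X_g=(\lambda(g)\otimes1)X(\lambda(g)^{-1}\otimes1).
\]
A scalar matrix $A$ is identified with $1\otimes A$.

If $G$ is discrete, $\mathrm M_d(G;H)$ is the space of functions $f:G\to B(H)$ that admit a factorization
\[
f(g_1\cdots g_d)=f_1(g_1)\cdots f_d(g_d),\qquad g_1,\dots,g_d\in G,
\]
with bounded functions $f_j:G\to B(H_j,H_{j-1})$ and Hilbert spaces $H_j$, where $H_0=H_d=H$. The norm $\norm{f}_{\mathrm M_d}$ is the infimum of $\prod_j\sup_g\norm{f_j(g)}$. Clearly $\mathrm M_{d+1}(G;H)\subseteq \mathrm M_d(G;H)$.

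We use the interpolation inequality \cite[Lemma 3.5]{KY26} in the following form.

\begin{lemma}\label{lem-interp}
If $U$ is unitary and $T$ is positive and invertible on the same Hilbert space, then $\norm{T^\theta UT^{-\theta}}\leq\norm{TUT^{-1}}^\theta$ for $0\leq\theta\leq1$.
\end{lemma}

\begin{proof}
The entire function $z\mapsto T^zUT^{-z}$ is bounded on the strip $0\leq\re z\leq1$. Its norm equals $1$ on the left edge and $\norm{TUT^{-1}}$ on the right edge. Apply the three-lines theorem.
\end{proof}

\subsection{Sparse projections}

A projection on $L^2(G)\otimes\C^n$ is called \textit{$\delta$-sparse} if it has the form $a=\sum_{i=1}^na_i\otimes e_{ii}$, where the $a_i\in L^\infty(G)$ are projections and $\sum_ia_i\leq\delta n$. Sparse projections commute with each other, and $a_g$ is $\delta$-sparse whenever $a$ is.

For countable groups, the next lemma is essentially the edge assignment of \cite{OA26a}, obtained there from Hall's marriage theorem. We use a superharmonic function instead, in the spirit of the Schur test argument in \cite[Section 2]{Pi05}.

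\begin{lemma}\label{lem-sparse}
Let $G$ be a non-amenable locally compact group. There are an integer $N\geq2$ and $\tau\in[\frac12,1)$ with the following property. For $\ell\geq1$, put $n=N^\ell$ and $\delta=2\tau^\ell$. Then there are $s_1,\dots,s_n\in G$ and $\delta$-sparse projections $p,q$ such that the unitary $D=\sum_{i=1}^n\rho(s_i)\otimes e_{ii}$ satisfies
\begin{equation}\label{eq-pq}
D^*pD=1-q.
\end{equation}
\end{lemma}

\begin{proof}
There is a finite symmetric set $S\ni e$ with $\norm{\sum_{s\in S}\rho(s)}<|S|$. Otherwise, uniform convexity would give unit vectors almost fixed by any finite subset of $\rho(G)$, and a cluster point of their vector states would be a right invariant mean on $L^\infty(G)$. Let $N=|S|$, and choose $\tau\in[\frac12,1)$ with $\norm{\sum_{s\in S}\rho(s)}\leq\tau N$.

List the products of $\ell$ elements of $S$, with repetitions, as $s_1,\dots,s_n$. Then
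\[
A=\sum_i\rho(s_i)=\sum_i\rho(s_i^{-1})
\]
has norm at most $\delta n/2$. Let $G_0$ be an open $\sigma$-compact subgroup containing $S$. The left cosets $C$ of $G_0$ are invariant under right translation by $S$, so we may define $p_i$ and $q_i$ on each coset separately. Take a strictly positive $f\in L^2(C)$ and set
\[
h=\sum_{k\geq0}(\delta n)^{-k}A^kf\in L^2(C).
\]
Then $h>0$ and $Ah\leq\delta nh$ almost everywhere on $C$. Define
\[
p_i=1_{\{\rho(s_i)h>h\}},\qquad q_i=1_{\{\rho(s_i^{-1})h\geq h\}}.
\]
Both $h\sum_ip_i$ and $h\sum_iq_i$ are at most $Ah$, so $p=\sum_i p_i\otimes e_{ii}$ and $q=\sum_i q_i\otimes e_{ii}$ are $\delta$-sparse. Finally, $p_i(xs_i^{-1})=1$ exactly when $h(x)>(\rho(s_i^{-1})h)(x)$. Hence $\rho(s_i)^*p_i\rho(s_i)=1-q_i$.
\end{proof}

We also need two standard facts about random matrices. For $I\subseteq\{1,\dots,n\}$, let $e_I$ be the corresponding coordinate projection of $\C^n$. The first fact is an uncertainty principle; compare \cite{LV10}. For $0<\delta\leq1$, put
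\[
\eta(\delta)=10\sqrt{\delta\log(\mathrm e/\delta)}.
\]

\begin{lemma}\label{lem-uncertainty}
For $n\geq1$ and $0<\delta\leq1$, there is a unitary $F\in M_n(\C)$ such that $\norm{e_IFe_J}\leq\eta(\delta)$ whenever $|I|,|J|\leq\delta n$. Consequently, $\norm{aFb}\leq\eta(\delta)$ for all $\delta$-sparse projections $a,b$.
\end{lemma}

\begin{proof}
We may assume that $\eta=\eta(\delta)<1$ and $r=\lfloor\delta n\rfloor\geq1$, so that $n\geq2$. It suffices to treat $|I|=|J|=r$. Let $F$ be Haar distributed. For unit vectors $x,y$,
\[
\mathbb P\left(|\langle Fx,y\rangle|>\eta/2\right)=(1-\eta^2/4)^{n-1}\leq\exp(-n\eta^2/8).
\]
The unit sphere of each $e_I\C^n$ has a $\frac14$-net with at most $9^{2r}$ points. The norm $\norm{e_IFe_J}$ is at most twice the maximum of $|\langle Fx,y\rangle|$ over the two relevant nets. Since $\binom nr\leq(\mathrm e/\delta)^{\delta n}$, the probability that some $\norm{e_IFe_J}$ exceeds $\eta$ is at most
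\[
\exp\left(n\left[2\delta\log(\mathrm e/\delta)+4\delta\log9-\eta^2/8\right]\right).
\]
This is less than $1$ because $2+4\log9<100/8$. The last assertion follows since $aFb$ is multiplication by a function whose values have the form $e_IFe_J$.
\end{proof}

The second fact is the existence of restricted isometries; see \cite{BDDW08} or \cite[Theorem 9.2]{FR13}. The real case implies the complex one by separating real and imaginary parts.

\begin{lemma}\label{lem-rip}
There is an absolute constant $C_0$ with the following property. If $1\leq r\leq n$ and $k\geq C_0r\log(\mathrm en)$, then some linear map $\Phi:\C^n\to\C^k$ satisfies
\[
\tfrac12\norm{\zeta}^2\leq\norm{\Phi\zeta}^2\leq\tfrac32\norm{\zeta}^2
\]
for all $\zeta\in\C^n$ with at most $r$ non-zero coordinates.
\end{lemma}

\subsection{Discrete quantum groups}

We refer to \cite{KV03,NT13} for this subsection, which is needed only in Section \ref{sec-quantum}. Let $\g$ be a discrete quantum group, so that $\ell^\infty(\g)=\prod_{\alpha\in\Irr(\widehat\g)}B(H_\alpha)$. A \textit{representation} of $\g$ is an element $V\in\ell^\infty(\g)\overline\otimes B(H)$ with $(\Delta\otimes\id)(V)=V_{13}V_{23}$. It is \textit{non-degenerate} if the vectors $(\omega\otimes\id)(V)\xi$, with $\omega\in\ell^1(\g)$ and $\xi\in H$, span a dense subspace. It is \textit{unitarizable} if $(1\otimes T)V(1\otimes T^{-1})$ is unitary for some invertible $T$. The multiplicative unitary $W$ is a unitary representation on $\ell^2(\g)$, and $\Delta(x)=W^*(1\otimes x)W$.

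Write $n_\alpha=\dim H_\alpha$ and $N_{\alpha,s}^\zeta=\dim\Mor(\zeta,\alpha\otimes s)$. Frobenius reciprocity gives $N_{\alpha,s}^\zeta=N_{\zeta,\overline s}^\alpha$. Hence $\zeta\subseteq\alpha\otimes s$ implies $d_s^{-1}\leq d_\alpha/d_\zeta\leq d_s$ and $n_\zeta\geq n_\alpha/n_s$. Comparing dimensions, we obtain
\begin{equation}\label{eq-ms}
m_s\leq n_s^2.
\end{equation}

Fix $s\in\Irr(\widehat\g)$ and $\overline R\in\Mor(1,s\otimes\overline s)$ with $\Vert\overline R\Vert^2=d_s$. For a finite-dimensional unitary representation $X$ of $\widehat\g$, write $\Mor(X)=\Mor(X,X)$. The partial trace $E_X:\Mor(X\otimes s)\to\Mor(X)$ is
\begin{equation}\label{eq-partial}
E_X(T)=(1\otimes\overline R^*)(T\otimes1)(1\otimes\overline R).
\end{equation}
If $\beta,\zeta$ are irreducible and $w\in\Mor(\zeta,\beta\otimes s)$ is an isometry, then taking categorical traces \cite[Section 2.2]{NT13} gives
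\begin{equation}\label{eq-trace}
E_\beta(ww^*)=d_\zeta/d_\beta.
\end{equation}

\section{The main results}

\subsection{Representations with prescribed similarity radius}

Given $s_1,\dots,s_n\in G$, a unitary $F\in M_n(\C)$ and a bounded operator-valued function $f$ on $G$, put
\begin{equation}\label{eq-v}
v(f)=\sum_{i=1}^nf(s_i^{-1})\otimes F^{\mathsf t}e_{ii},
\end{equation}
where $F^{\mathsf t}$ is the transpose of $F$. This is a unitary times a block diagonal operator, so
\begin{equation}\label{eq-vbound}
\norm{v(f)}\leq\sup_{g\in G}\norm{f(g)}.
\end{equation}
In particular, for a uniformly bounded representation $\pi$ and an invertible $T$,
\begin{equation}\label{eq-test}
\norm{v(\pi)^R}\leq\norm{T}\norm{T^{-1}}\,\norm{T\pi(\cdot)T^{-1}}^R,\qquad R\geq1.
\end{equation}
We therefore look for representations $\pi$ for which $\norm{v(\pi)^R}$ is almost as large as $\norm{\pi}^R$.

\begin{proposition}\label{prop-weight}
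Let $G$ be non-amenable and inner amenable, and let $L,R\geq1$ be integers. There are $s_1,\dots,s_n\in G$, a unitary $F\in M_n(\C)$ and a bounded operator $Q\geq1$ on $L^2(G)\otimes\C^n$ such that the representations
\[
\sigma_\theta(g)=Q^{\theta/2}(\lambda(g)\otimes1)Q^{-\theta/2},\qquad0\leq\theta\leq1,
\]
satisfy
\begin{equation}\label{eq-two}
\norm{\sigma_\theta}\leq(L+2)^{\theta/2}\qquad\text{and}\qquad\norm{v(\sigma_\theta)^R}\geq\tfrac12L^{R\theta/2}.
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem-sparse} with $\ell$ so large that $\delta\leq\frac1{16}$ and $\eta=\eta(\delta)$ satisfies
\begin{equation}\label{eq-small}
RL^R(\delta+2R\eta)\leq1.
\end{equation}
Let $F$ be given by Lemma \ref{lem-uncertainty}. The unitary $u=DF$ commutes with $\lambda\otimes1$, and \eqref{eq-pq} gives
\begin{equation}\label{eq-key}
(1-p)u=DqF.
\end{equation}
Define projections $P_0=1$ and $P_j=u^{j-1}pu^{1-j}$ for $1\leq j\leq R$, and set
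\[
Q=\sum_{j=0}^RL^jP_j.
\]

We begin with the upper bound. For $g\in G$ and $2\leq j\leq R$, it follows from \eqref{eq-key} that
\[
\norm{(1-P_{j-1})(P_j)_g}=\norm{(1-p)up_g}=\norm{qFp_g}\leq\eta,
\]
since $q$ and $p_g$ are $\delta$-sparse. For $j=1$ the left side vanishes. Any two projections $a,b$ satisfy $a=bab+(1-b)a+ba(1-b)$, and hence $a\leq b+2\norm{(1-b)a}$. Therefore
\begin{equation}\label{eq-flag}
(P_j)_g\leq P_{j-1}+2\eta,\qquad g\in G,\quad1\leq j\leq R.
\end{equation}
Summing these inequalities and using \eqref{eq-small}, we get
\[
Q_g\leq1+\sum_{j=1}^RL^jP_{j-1}+2\eta RL^R\leq LQ+2\leq(L+2)Q.
\]
Thus $\sigma_1(g)^*\sigma_1(g)=Q^{-1/2}Q_{g^{-1}}Q^{-1/2}\leq L+2$, and Lemma \ref{lem-interp} gives the first inequality in \eqref{eq-two}.

For the lower bound we work on $L^2(G)\otimes\C^n\otimes\C^n$, with the operators above acting on the first two legs. Let $\xi\in L^2(G)$ be a unit vector, to be chosen below, and put
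\[
\Omega=\xi\otimes\omega,\qquad\omega=n^{-1/2}\sum_{i=1}^ne_i\otimes e_i.
\]
Every $\delta$-sparse projection $a$ satisfies
\[
\norm{a\Omega}^2=\norm{aF\Omega}^2=\frac1n\sum_i\norm{a_i\xi}^2\leq\delta.
\]
Iterating \eqref{eq-flag} with $g=e$ shows that $P_j\leq p+2R\eta$ for $j\geq1$. Hence
\begin{equation}\label{eq-low}
\langle Q\Omega,\Omega\rangle\leq1+RL^R(\delta+2R\eta)\leq2.
\end{equation}
On the other hand, by \eqref{eq-key},
\begin{equation}\label{eq-high}
\norm{P_Ru^R\Omega}^2=\norm{pu\Omega}^2=1-\norm{qF\Omega}^2\geq\tfrac{15}{16}.
\end{equation}

We now pass from right translations to left translations. For $\mathbf i=(i_1,\dots,i_R)$, write $s_{\mathbf i}=s_{i_1}\cdots s_{i_R}$ and $A_{\mathbf i}=e_{i_1i_1}F\cdots e_{i_Ri_R}F$. Since $(A\otimes1)\omega=(1\otimes A^{\mathsf t})\omega$ for every matrix $A$, we have
\[
u^R\Omega=\sum_{\mathbf i}\rho(s_{\mathbf i})\xi\otimes(1\otimes A_{\mathbf i}^{\mathsf t})\omega,
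\qquad
v(\sigma_0)^R\Omega=\sum_{\mathbf i}\lambda(s_{\mathbf i}^{-1})\xi\otimes(1\otimes A_{\mathbf i}^{\mathsf t})\omega.
\]
These sums are finite. By inner amenability we can choose $\xi$ so that they differ by at most $\frac15$ in norm. (For discrete $G$ and $\xi=\delta_e$, they are equal.) Then \eqref{eq-high} gives $\norm{P_Rv(\sigma_0)^R\Omega}\geq\frac34$.

Finally, $Q\geq L^RP_R$ implies $Q^\theta\geq L^{R\theta}P_R$ by the L\"owner--Heinz inequality, and $Q\geq1$ implies $Q^\theta\leq Q$. Since $v(\sigma_\theta)=Q^{\theta/2}v(\sigma_0)Q^{-\theta/2}$, we conclude from \eqref{eq-low} that
\[
\norm{v(\sigma_\theta)^R}\geq\frac{\norm{Q^{\theta/2}v(\sigma_0)^R\Omega}}{\norm{Q^{\theta/2}\Omega}}\geq\frac{3}{4\sqrt2}L^{R\theta/2}\geq\frac12L^{R\theta/2}.\qedhere
\]
\end{proof}

We next choose the exponents as in \cite[Corollary 3.8]{KY26}. The two estimates in \eqref{eq-two} then match in the limit.

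\begin{theorem}\label{thm-radius}
Let $G$ be a non-amenable, inner amenable locally compact group, and let $c>1$. There are representations $\pi_z$, $|\re z|\leq1$, on a common Hilbert space such that $z\mapsto\pi_z(g)$ is holomorphic in the open strip for each $g\in G$, and
\[
\rad(\pi_z)=\norm{\pi_z}=c^{|\re z|}.
\]
\end{theorem}

\begin{proof}
For each integer $m\geq c^2$, apply Proposition \ref{prop-weight} with $L=R=m$. Denote the resulting operator by $Q_m$ and the associated map \eqref{eq-v} by $v_m$. Put
\[
\theta_m=\frac{2\log c}{\log(m+2)}\in(0,1),\qquad
\pi_z(g)=\bigoplus_{m\geq c^2}Q_m^{z\theta_m/2}(\lambda(g)\otimes1)Q_m^{-z\theta_m/2}.
\]
On each summand, $\pi_{x+iy}$ is unitarily equivalent to $\pi_x$, and $\pi_{-x}(g)=\pi_x(g^{-1})^*$. Neither operation changes the norm or the radius, so it suffices to consider $z=x\in[0,1]$.

By \eqref{eq-two}, each summand of $\pi_x$ has norm at most $(m+2)^{x\theta_m/2}=c^x$. Thus the direct sum is well defined and $\norm{\pi_x}\leq c^x$. Strong continuity in $g$ and holomorphy in $z$ pass to uniformly bounded direct sums.

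Let $T$ be invertible, and put $a=\norm{T\pi_x(\cdot)T^{-1}}$. The operator $v_m(\pi_x)$ decomposes along the summands of $\pi_x$. Applying \eqref{eq-two} to the $m$-th summand, and then \eqref{eq-test} to $\pi_x$, we obtain
\[
\tfrac12\,m^{mx\theta_m/2}\leq\norm{v_m(\pi_x)^m}\leq\norm{T}\norm{T^{-1}}a^m.
\]
Take $m$-th roots and let $m\to\infty$. Since $m^{\theta_m/2}\to c$, this gives $a\geq c^x$. Hence $\rad(\pi_x)\geq c^x\geq\norm{\pi_x}\geq\rad(\pi_x)$.
\end{proof}

Keeping $R$ fixed and letting $L$ grow gives the rest of Main Result 1.

\begin{corollary}
If $G$ is a non-amenable discrete group, then $\mathrm M_{d+1}(G;\ell^2)\neq\mathrm M_d(G;\ell^2)$ for every $d\geq1$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop-weight} with $R=d+1$ and $L\in\mathbb N$. In the notation of its proof, put $\Lambda_L(f)=\sum_{\mathbf i}f(s_{\mathbf i}^{-1})\otimes A_{\mathbf i}^{\mathsf t}$. A factorization $f(g_1\cdots g_R)=f_1(g_1)\cdots f_R(g_R)$ gives $\Lambda_L(f)=v(f_1)\cdots v(f_R)$. So $\norm{\Lambda_L(f)}\leq\norm{f}_{\mathrm M_{d+1}}$ by \eqref{eq-vbound}.

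We have $\Lambda_L(\sigma_1)=v(\sigma_1)^{d+1}$. By \eqref{eq-two}, the function $(L+2)^{-d/2}\sigma_1$ therefore has a compression $f^{(L)}$ to a finite-dimensional subspace with
\[
\Vert f^{(L)}\Vert_{\mathrm M_{d+1}}\geq\Vert\Lambda_L(f^{(L)})\Vert\geq\tfrac14L^{(d+1)/2}(L+2)^{-d/2}.
\]
The right side tends to infinity with $L$. On the other hand, $f^{(L)}$ has a factorization into $d$ contractive factors, because $\sigma_1$ is multiplicative and $\norm{\sigma_1}\leq(L+2)^{1/2}$. Hence $\bigoplus_Lf^{(L)}$ lies in $\mathrm M_d(G;\ell^2)$ but not in $\mathrm M_{d+1}(G;\ell^2)$.
\end{proof}

\begin{example}[Open subgroups and quotients]
Suppose that an open subgroup $G_0$ of a locally compact group $G$ has a non-amenable, inner amenable quotient. Lift the representation $\pi_1$ of Theorem \ref{thm-radius} to $G_0$, and induce it to $G$. The result has norm $c$ by \cite[Lemma 3.14]{KY26}. Its restriction to $G_0$ contains the lifted representation, and the radius does not increase on passing to subgroups or invariant subspaces. So $G$ has a representation whose norm and radius both equal $c$.
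\end{example}

\subsection{Deformation rigid groups are amenable}

In this subsection $G$ is discrete. For $k\in\mathbb N\cup\{\infty\}$, let $\cL_k=\ell^2(G)^{\oplus k}$ with the representation $\lambda^{\oplus k}$. The \textit{defect} of an operator $X$ between two such spaces is
\[
\partial(X)=\sup_{g\in G}\norm{X_g-X}.
\]
We have $\partial(X^*)=\partial(X)$ and $\partial(XY)\leq\partial(X)\norm{Y}+\norm{X}\partial(Y)$.

The first step is to embed a larger multiple of $\lambda$ into a smaller one with small defect. The operator $X$ below is a rectangular variant of the masked operators of \cite{OA26a}, and its defect is estimated in the same way. The additional points are that $X$ is bounded below and that consecutive scales fit together.

\begin{proposition}\label{prop-isometries}
Let $G$ be non-amenable. There are positive integers $k_\ell$ and isometries
\[
V_\ell:\cL_{k_{\ell+1}}\oplus\cL_1\longrightarrow\cL_{k_\ell},
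\]
defined for all large $\ell$, such that $\sum_\ell\partial(V_\ell)<\infty$.
\end{proposition}

\begin{proof}
Let $N$ and $\tau$ be as in Lemma \ref{lem-sparse}, and put
\[
k_\ell=\lceil\tau^{\ell/2}N^\ell\rceil,\qquad\delta'_\ell=2N\tau^{\ell/2}.
\]
Fix $\ell$, let $n,\delta,D,p,q$ be given by that lemma, and put $r=\lfloor2\delta n\rfloor$. Since $N\geq2$ and $\tau N\geq1$, we have
\[
r\geq1,\qquad2\delta\leq\delta'_\ell,\qquad k_{\ell+1}+1\leq\delta'_\ell n.
\]
For all large $\ell$, we also have $\delta'_\ell\leq1$, $\eta_\ell:=\eta(\delta'_\ell)\leq\frac12$ and $k_\ell\geq C_0r\log(\mathrm en)$. Moreover, $\sum_\ell\eta_\ell<\infty$ because $\delta'_\ell$ decays geometrically.

Let $\Phi:\C^n\to\C^{k_\ell}$ be given by Lemma \ref{lem-rip}. Apply Lemma \ref{lem-uncertainty} with $\delta'_\ell$, and let $J:\C^{k_{\ell+1}+1}\to\C^n$ be the isometry formed by the first $k_{\ell+1}+1$ columns of the resulting unitary. Every $2\delta$-sparse projection $a$ then satisfies
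\begin{equation}\label{eq-PhiJ}
\tfrac12a\leq a\Phi^*\Phi a\leq\tfrac32a,\qquad\norm{aJ}\leq\eta_\ell.
\end{equation}
Consider
\[
X=\Phi pDJ:\cL_{k_{\ell+1}+1}\longrightarrow\cL_{k_\ell}.
\]
By \eqref{eq-pq}, $\norm{pDJ\xi}^2=\norm{\xi}^2-\norm{qJ\xi}^2\geq\frac34\norm{\xi}^2$. Hence \eqref{eq-PhiJ} gives $\frac14\leq X^*X\leq4$.

For $g\in G$, the projections $a=|p_g-p|$ and $b=|q_g-q|$ are $2\delta$-sparse. Since $D_g=D$, \eqref{eq-pq} gives $aD=Db$. Therefore
\[
X_g-X=\Phi(p_g-p)DJ=(\Phi a)(p_g-p)D(bJ),
\]
and $\partial(X)\leq2\eta_\ell$ by \eqref{eq-PhiJ}.

Let $V_\ell=X(X^*X)^{-1/2}$, which is an isometry. The formula $A^{-1/2}=\frac1\pi\int_0^\infty(A+t)^{-1}t^{-1/2}\,dt$ shows that $\norm{A^{-1/2}-B^{-1/2}}\leq4\norm{A-B}$ for $A,B\geq\frac14$. As $\partial(X^*X)\leq4\partial(X)$, we obtain
\[
\partial(V_\ell)\leq2\partial(X)+2\cdot16\,\partial(X)\leq68\eta_\ell.\qedhere
\]
\end{proof}

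Summability allows us to compose infinitely many of these isometries. The usual absorption argument, as in Pe\l czy\'nski's decomposition method, then produces a unitary.

\begin{theorem}\label{thm-deform}
Let $G$ be a non-amenable discrete group and let $\varepsilon>0$. There are $k\in\mathbb N$ and a unitary $U:\cL_\infty\to\cL_k$ with $\partial(U)<\varepsilon$.
\end{theorem}

\begin{proof}
Choose $\ell$ with $\varepsilon'=\sum_{i\geq\ell}\partial(V_i)<\varepsilon/4$, and let $k=k_\ell$. Define isometries $Y_j:\cL_{k_{\ell+j}}\oplus\cL_j\to\cL_k$ by $Y_1=V_\ell$ and
\[
Y_{j+1}(\xi;\zeta_1,\dots,\zeta_{j+1})=Y_j\left(V_{\ell+j}(\xi,\zeta_{j+1});\zeta_1,\dots,\zeta_j\right).
\]
Then $\partial(Y_{j+1})\leq\partial(Y_j)+\partial(V_{\ell+j})$, so $\partial(Y_j)\leq\varepsilon'$ for all $j$. Moreover,
\[
Y_{j+1}(0;\zeta_1,\dots,\zeta_j,0)=Y_j(0;\zeta_1,\dots,\zeta_j).
\]
The restrictions of the $Y_j$ to the invariant subspaces $0\oplus\cL_j$ thus extend to a single isometry $Y:\cL_\infty\to\cL_k$, and $\partial(Y)\leq\varepsilon'$.

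Let $Z:\cL_\infty\oplus\cL_\infty\to\cL_\infty$ be a unitary that relabels the summands, so that $\partial(Z)=0$. Identify $\cL_\infty$ with $\cL_k\oplus\cL_\infty$ in the same way, and put
\[
U(\xi,\zeta)=(1-YY^*)\xi+YZ(Y^*\xi,\zeta),\qquad\xi\in\cL_k,\quad\zeta\in\cL_\infty.
\]
This operator is the identity on $(\operatorname{ran}Y)^\perp$, and it maps $\operatorname{ran}Y\oplus\cL_\infty$ unitarily onto $\operatorname{ran}Y$. Hence $U$ is unitary, and $\partial(U)\leq4\partial(Y)<\varepsilon$.
\end{proof}

\begin{corollary}
For a discrete group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ is amenable.
\item $G$ is deformation rigid.
\item The representation $\lambda^{\oplus\infty}$ is locally rigid.
\end{enumerate}
\end{corollary}

\begin{proof}
The implication (1)$\Rightarrow$(2) is known. If $\sup_g\norm{\pi(g)-\sigma(g)}<1$, then averaging $\sigma(g)\pi(g)^{-1}$ with an invariant mean gives an invertible intertwiner, whose polar part is a unitary equivalence. The implication (2)$\Rightarrow$(3) is trivial.

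Suppose that $G$ is not amenable, and let $\varepsilon>0$. With $U$ as in Theorem \ref{thm-deform}, the unitary representation $\sigma=U^*\lambda^{\oplus k}(\cdot)U$ is within uniform distance $\varepsilon$ of $\lambda^{\oplus\infty}$. Its commutant is isomorphic to the finite von Neumann algebra $M_k(\rho(G)'')$, while the commutant of $\lambda^{\oplus\infty}$ contains a non-unitary isometry. The two representations are therefore inequivalent, and (3) fails.
\end{proof}

\subsection{Non-unitarizable representations of amenable discrete quantum groups}\label{sec-quantum}

Let $\g$ be a discrete quantum group and fix $s\in\Irr(\widehat\g)$. Here the operator to be interpolated records how the quantum dimension changes under tensoring with $s$. For $\alpha\in\Irr(\widehat\g)$, let $K_\alpha\in\Mor(\alpha\otimes s)$ act as the scalar $d_\alpha/d_\zeta$ on the $\zeta$-isotypic component, for each $\zeta$. Then
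\[
K=(K_\alpha)_\alpha\in\ell^\infty(\g)\otimes B(H_s),\qquad d_s^{-1}\leq K\leq d_s.
\]
The following inequality is of Pimsner--Popa type \cite{PP86}. Its constant depends only on the fusion rules.

\begin{lemma}\label{lem-K}
We have $1\otimes K\leq m_s^2\,(\Delta\otimes\id)(K)$.
\end{lemma}

\begin{proof}
Let $\beta$ be irreducible and let $A\in\Mor(\beta\otimes s)$ be positive. Diagonalize it as $A=\sum_jt_jw_jw_j^*$, with $t_j\geq0$ and isometries $w_j\in\Mor(\zeta_j,\beta\otimes s)$ such that $\sum_jw_jw_j^*=1$. By \eqref{eq-trace}, $E_\beta(A)=\sum_jt_jd_{\zeta_j}/d_\beta$. Each term is at most the sum, so
\begin{equation}\label{eq-PP}
A\leq E_\beta(A)K_\beta.
\end{equation}
The same formula gives $E_\beta(K_\beta)=\sum_\zeta N_{\beta,s}^\zeta\leq m_s$.

Fix irreducible $\gamma,\alpha$ and put $X=\gamma\otimes\alpha$. Let $T=1\otimes K_\alpha$ and $K_X$ be the $(\gamma,\alpha)$-blocks of $1\otimes K$ and $(\Delta\otimes\id)(K)$, respectively. By the definition of $\Delta$,
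\[
K_X(y\otimes1)=(y\otimes1)K_\beta,\qquad y\in\Mor(\beta,X).
\]
Both $T$ and $K_X$ belong to $\Mor(X\otimes s)$, and $E_X(T)=1\otimes E_\alpha(K_\alpha)\leq m_s$. If $y\in\Mor(\beta,X)$ is an isometry, then $(y^*\otimes1)T(y\otimes1)$ has partial trace $y^*E_X(T)y$ by \eqref{eq-partial}. So \eqref{eq-PP} gives
\begin{equation}\label{eq-block}
(y^*\otimes1)T(y\otimes1)\leq m_sK_\beta.
\end{equation}

Now let $\zeta$ be irreducible and let
\[
w\in\Mor(\zeta,X\otimes s)\cong\bigoplus_\beta\Mor(\beta,X)\otimes\Mor(\zeta,\beta\otimes s).
\]
Taking a Schmidt decomposition in each summand, we can write $w=\sum_{j=1}^k(y_j\otimes1)w_j$. Here the $y_j\in\Mor(\beta_j,X)$ are isometries with mutually orthogonal ranges, $w_j\in\Mor(\zeta,\beta_j\otimes s)$, and
\[
k\leq\sum_\beta N_{\beta,s}^\zeta=\sum_\beta N_{\zeta,\overline s}^\beta\leq m_s.
\]
By the Cauchy--Schwarz inequality and \eqref{eq-block},
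\[
w^*Tw\leq k\sum_jw_j^*(y_j^*\otimes1)T(y_j\otimes1)w_j\leq m_s^2\sum_jw_j^*K_{\beta_j}w_j=m_s^2\,w^*K_Xw.
\]
Since $\Mor(X\otimes s)\cong\bigoplus_\zeta B(\Mor(\zeta,X\otimes s))$, this proves $T\leq m_s^2K_X$.
\end{proof}

\begin{theorem}\label{thm-quantum}
Let $\g$ be a discrete quantum group satisfying \eqref{eq-criterion}, and let $1<c<2$. Then $\g$ has a non-degenerate representation $V$ with $\norm{V}\leq c$ that is not invertible. In particular, $V$ is not unitarizable.
\end{theorem}

\begin{proof}
For $s\in\Irr(\widehat\g)$, let $K$ be as above and let $U=W\otimes1_{H_s}$. For $0\leq\theta\leq1$, consider the representation
\[
V_{s,\theta}=(1\otimes K^{-\theta/2})U(1\otimes K^{\theta/2})
\]
on $\ell^2(\g)\otimes H_s$. It is non-degenerate, being similar to a unitary representation. By Lemma \ref{lem-K},
\[
U^*(1\otimes K^{-1})U=(\Delta\otimes\id)(K)^{-1}\leq m_s^2(1\otimes K^{-1}).
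\]
Thus $\norm{V_{s,1}}\leq m_s$, and $\norm{V_{s,\theta}}\leq m_s^\theta$ by Lemma \ref{lem-interp}.

On the other hand,
\[
V_{s,\theta}^{-1}U=(1\otimes K^{-\theta/2})(\Delta\otimes\id)(K^{\theta/2}).
\]
Let $\epsilon$ be the trivial representation of $\widehat\g$. Since $K_\epsilon=d_s^{-1}$, the $(\overline s,\epsilon)$-block of this operator is $d_s^{\theta/2}K_{\overline s}^{\theta/2}$. Since $\epsilon\subseteq\overline s\otimes s$, we have $\norm{K_{\overline s}}=d_s$. Hence $\Vert V_{s,\theta}^{-1}\Vert\geq d_s^\theta$.

Put $\theta(s)=\log c/\log(1+m_s)\in(0,1)$ and $V=\bigoplus_sV_{s,\theta(s)}$. Then $V$ is non-degenerate and $\norm{V}\leq c$. By \eqref{eq-criterion}, the numbers $d_s^{\theta(s)}$ are unbounded, so $V$ has no bounded inverse.
\end{proof}

\begin{example}[Subexponential growth]
Suppose that $\g$ has subexponential growth, that is, $\log\sum_{\alpha\subseteq X^{\otimes k}}n_\alpha^2=o(k)$ for every finite-dimensional unitary representation $X$ of $\widehat\g$. Then $\g$ is amenable \cite{BV09}. If $\g$ is not of Kac type, some modular matrix $Q_\beta$ has norm larger than $1$. As in \cite[Example 3.9]{KY26}, there are irreducible $s_k\subseteq\beta^{\otimes k}$ with $d_{s_k}\geq\norm{Q_{s_k}}=\norm{Q_\beta}^k$. By \eqref{eq-ms}, $\log(1+m_{s_k})=o(k)$, so Theorem \ref{thm-quantum} applies. This includes the duals of all Drinfeld--Jimbo deformations $G_q$ with $0<q<1$.

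Together with the Kac case \cite[Section 4.1]{BY19}, this shows that a discrete quantum group of subexponential growth has only unitarizable non-degenerate representations if and only if it is of Kac type.
\end{example}

\begin{example}[Fusion rules of $SU(2)$ and $SO(3)$]
For $\widehat\g=O_F^+$, the irreducible representations are indexed by integers $k\geq0$, and $m_k=k+1$ \cite{Ba96}. The dimensions $d_k$ grow exponentially as soon as $d_1>2$. Theorem \ref{thm-quantum} therefore extends \cite[Main Result 3(2)]{KY26} to the non-Kac quantum groups $\mathbb FO_F$ with $F\in\operatorname{GL}_2(\C)$. It also applies to the duals of the quantum permutation groups $S_N^+$ with $N\geq5$, for which $m_k=2k+1$ and $d_k$ grows exponentially \cite{Ba99}.
\end{example}

\end{document}
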